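\documentclass[12pt]{amsart}
\usepackage{a4wide,amsmath,amssymb}
\allowdisplaybreaks

\let\pa\partial
\let\eps\varepsilon
\newcommand{\N}{{\mathbb N}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\E}{{\mathbb E}}
\newcommand{\im}{\operatorname{Im}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\diag}{\operatorname{diag}}
\newcommand{\av}[1]{\langle #1\rangle}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}{Definition}

\begin{document}

\title[Gas dynamics limit of the weakly damped Toda chain]{Gas dynamics limit of the \\ weakly damped Toda chain beyond shocks}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A periodic chain of $N$ particles, coupled by exponential springs and by linear dashpots of strength $\gamma$, is studied in the hyperbolic scaling. If $1/N\ll\gamma\ll N$, its motion converges along subsequences, strongly and globally in time, to an entropy solution of the Lagrangian equations of gas dynamics. The data may be large, vacuum may form, and no bounds on the solutions are assumed. The threshold $1/N$ is optimal: if $N\gamma$ is bounded, strong convergence fails for all bounded nonconstant data. In particular, the limit holds in a range where the lattice dispersion dominates the viscosity and the classical entropy estimates are not available. The proof uses the resolvent of the Lax matrix as a family of discrete entropies.
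\end{abstract}

\maketitle

\section{Introduction}

This paper determines how much friction a chain of particles needs in order to reproduce the shock waves of gas dynamics. We consider the periodic Toda chain with dashpots,
\begin{equation}\label{1.chain}
\begin{aligned}
  \dot r_j &= N(u_{j+1}-u_j), \\
  \dot u_j &= N\big(p(r_{j-1})-p(r_j)\big) + N\gamma(u_{j+1}-2u_j+u_{j-1}),
  \quad j\in\Z/N\Z,\ t>0.
\end{aligned}
\end{equation}
Here, $u_j$ is the velocity of the $j$th particle, $r_j\in\R$ is the elongation of the $j$th spring, $p(r)=e^{-r}$ is the spring force, and $\gamma=\gamma_N\ge 0$ is the microscopic friction coefficient. Time has been accelerated by the factor $N$. With the mass coordinate $x=j/N\in\T=\R/\Z$, the formal limit $N\to\infty$, $\gamma/N\to 0$ is the $p$-system
\begin{equation}\label{1.p}
  \pa_t r-\pa_x u=0, \quad \pa_t u+\pa_x p(r)=0 \quad\mbox{in }\T,\ t>0.
\end{equation}

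\subsection{Motivation and model setting}

Von Neumann \cite{Neu44} proposed to compute gas flows with shocks by means of a frictionless chain. He expected that the oscillations behind a shock would average to the correct solution. Lax \cite{Lax86} argued that they do not; see also \cite{HoLa91}. The usual remedy is a viscosity that spreads a shock over a few lattice sites \cite{NeRi50}, which corresponds to $\gamma$ of order one. It is natural to ask how close to Hamiltonian the chain can be if its limit is still to be \eqref{1.p}.

A heuristic argument suggests an answer. By Taylor expansion, \eqref{1.chain} adds to \eqref{1.p} a viscosity of size $\gamma/N$ and a dispersion of size $1/N^2$. Lattice oscillations are damped at the rate $N\gamma$. For small $\gamma$, a shock should therefore carry a train of about $1/\gamma$ large oscillations, whose macroscopic length is $1/(N\gamma)$. This train disappears in the limit precisely when $N\gamma\to\infty$. We prove that this is the correct condition.

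The obstacle is the following. Let $\delta f_j=f_{j+1}-f_j$ and $\av{f}=N^{-1}\sum_jf_j$. Compensated compactness requires bounds on the production of a large family of entropies of \eqref{1.p}. Even for bounded solutions, the chain rule produces errors of size $N\av{|\delta r|^2+|\delta u|^2}$, while the friction controls at best $\gamma$ times this quantity. Hence, the classical argument stops at $\gamma\sim 1$, where the dispersion equals the square of the viscosity.

There are two further difficulties. The dashpots act on the velocities only, so the usual invariant regions are lost, and we have to work with finite-energy solutions. Moreover, the chain can tear, so the weak limit of $r$ may be a measure.

\subsection{Key ideas}

We set $a=e^{-r/2}$ and $U=(u,a)$. The chain has two Lyapunov functionals. The energy controls $\delta u$, and a discrete version of the functional of Kanel' \cite{Kan68} and Bresch--Desjardins \cite{BrDe03} controls $\delta a$. Together, they give
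\begin{equation}\label{1.diss}
  N\gamma\int_0^\infty\av{|\delta U|^2}dt\le C.
\end{equation}
Let $L$ be Flaschka's Lax matrix \cite{Fla74}, with diagonal entries $u_j$ and off-diagonal entries $a_j$. Then \eqref{1.diss} is a Hilbert--Schmidt bound for the difference between $L$ and its translate.

Instead of evaluating an entropy at $U_j$, we use the diagonal entries of $(z-L)^{-1}$ for $z\in\C\setminus\R$. Without friction, they satisfy an exact local conservation law. With friction, the resolvent identity bounds their production by \eqref{1.diss}, however large the entries of $L$ are. The condition $N\gamma\to\infty$ is needed only to ensure that $\delta U\to 0$. The resolvent can then be replaced by that of a matrix with constant coefficients, whose spectral measure is the arcsine law $\mu_U$ on $[u-2a,u+2a]$. This leads to the entropy pairs
\begin{equation}\label{1.eta}
\begin{aligned}
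  \eta_F(U) &= \int Fd\mu_U=\frac1\pi\int_0^\pi F(u+2a\cos\theta)d\theta, \\
  q_F(U) &= \frac12\int(\lambda-u)F(\lambda)d\mu_U(\lambda)
  =\frac{2a^2}{\pi}\int_0^\pi F'(u+2a\cos\theta)\sin^2\theta\,d\theta.
\end{aligned}
\end{equation}
We write $(\eta_z,q_z)$ if $F(\lambda)=(z-\lambda)^{-1}$. The choice $F(\lambda)=\lambda^2/2$ gives the energy $e=u^2/2+p(r)$ and its flux $up(r)$.

Tartar's commutation relation for the pairs $(\eta_z,q_z)$ defines a Herglotz function of $z$. Its boundary behavior forces the Young measure to be a Dirac mass, with no assumption on the support. Finally, a study of the limit $z\to\mathrm{i}\infty$ shows that the friction transfers no energy to or from arbitrarily large eigenvalues. This excludes concentrations and yields the local energy inequality.

\subsection{State of the art}

The frictionless Toda chain has been analyzed by inverse spectral methods. We refer to \cite{VDO91} for the shock problem and to \cite{DeMc98} for the continuum limit. After breaking, the limit is oscillatory and is not described by \eqref{1.p}.

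Viscous approximations of $2\times2$ systems were treated by DiPerna \cite{DiP83} with the compensated compactness method of Murat and Tartar \cite{Mur78,Tar79}. Unbounded solutions were considered in \cite{She94}, and the inviscid limit with physical viscosity and vacuum was proved in \cite{ChPe10}. In the presence of dispersion, convergence was shown by Schonbek \cite{Sch82} for the Korteweg--de Vries--Burgers equation and by Germain and LeFloch \cite{GeLe16} for capillary fluids. In both works, the dispersion is at most of the order of the squared viscosity, which for \eqref{1.chain} means $\gamma\ge c>0$. Perthame and Ryzhik \cite{PeRy07} studied the regime in which the dispersion is merely small compared to the viscosity, the analog of $N\gamma\to\infty$, and proved convergence for traveling waves of the scalar equation.

For anharmonic chains at positive temperature, limits in the shock regime were obtained by Fritz \cite{Fri11} and by Marchesani and Olla \cite{MaOl18}. They treat a class of nonintegrable springs, but their artificial viscosity acts on both variables and its strength is much larger than $\sqrt N$. We are not aware of an earlier derivation of gas dynamics beyond shocks from a chain whose microscopic friction tends to zero.

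Several of our tools have precedents. The diagonal Green's function is used as a conserved density by Killip and Vi\c{s}an \cite{KiVi19} for the Korteweg--de Vries equation. The arcsine law for slowly varying Jacobi matrices is classical \cite{DeMc98,KuVa99}. Our reduction of the Young measure is a complex-analytic counterpart of the argument of Lions, Perthame, and Tadmor \cite{LPT94}, who also divide the commutation relation by the averaged entropies.

\subsection{Main results}

We identify a lattice function $f$ with the step function that equals $f_j$ on $[j/N,(j+1)/N)$, and we write $r^N$, $u^N$, $a^N$ when the dependence on $N$ matters. For a function or measure $f$ on $\T$ and $0<\ell\le1/2$, the average of $f$ over $[x-\ell,x+\ell)$ is denoted by $f_\ell(x)$.

\begin{definition}\label{def}
A triple $(r,u,\kappa)$ is an {\em entropy solution} to \eqref{1.p} with data $(r^0,u^0)$ if the following conditions hold. The functions $r$ and $e=u^2/2+p(r)$ belong to $L^\infty(0,\infty;L^1(\T))$, the flux $up(r)$ is integrable on $(0,T)\times\T$ for all $T>0$, and $\kappa(t)$ is a bounded, weakly* measurable family of nonnegative measures on $\T$. There is a finite measure $m\ge0$ on $[0,\infty)\times\T$ such that for all $\phi\in C_0^\infty([0,\infty)\times\T)$,
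\begin{align}
  \int_0^\infty\int_\T(r\pa_t\phi-u\pa_x\phi)dxdt
  +\int_0^\infty\int_\T\pa_t\phi\,d\kappa(t)dt+\int_\T r^0\phi(0)dx &= 0, \label{1.w1} \\
  \int_0^\infty\int_\T\big(u\pa_t\phi+p(r)\pa_x\phi\big)dxdt+\int_\T u^0\phi(0)dx &= 0, \label{1.w2} \\
  \int_0^\infty\int_\T\big(e\pa_t\phi+up(r)\pa_x\phi\big)dxdt+\int_\T e^0\phi(0)dx &= \int\phi\,dm, \label{1.w3}
\end{align}
where $e^0$ is the energy density of the data. Finally, for all $T>0$,
\begin{equation}\label{1.vac}
  \lim_{\ell\to0}\int_0^T\int_\T p(r)\kappa_\ell\,dxdt=0.
\end{equation}
\end{definition}

The measure $\kappa$ describes vacuum, which has positive length but no mass \cite{Wag87}. It already appears in Riemann problems with a large positive velocity jump. Condition \eqref{1.vac} says that the pressure vanishes in the vacuum. Since $p(r)>0$ a.e., it implies by Fatou's lemma that $\kappa(t)$ is singular for a.e.\ $t$.

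Our hypotheses are:
\begin{itemize}
\item[(A1)] Initial data: $r^0$, $u^0$, $a^0=e^{-r^0/2}\in L^2(\T)$, and $(r^N,u^N,a^N)(0)\to(r^0,u^0,a^0)$ strongly in $L^2(\T)$.
\item[(A2)] Friction: $\gamma/N\to0$, and $\gamma^2\av{|\delta r^N(0)|^2}$ is bounded.
\end{itemize}
The last condition follows from (A1) if $\gamma$ is bounded. For large $\gamma$, it can be met by mollifying $r^0$.

\begin{theorem}[Limit $N\to\infty$]\label{thm.lim}
Let (A1)--(A2) hold and let $N\gamma\to\infty$. Then there are an entropy solution $(r,u,\kappa)$ to \eqref{1.p} with data $(r^0,u^0)$ and a subsequence such that for all $T>0$,
\begin{align*}
  (u^N,a^N)\to(u,e^{-r/2}) &\quad\mbox{strongly in }L^2((0,T)\times\T)\mbox{ and a.e.}, \\
  r^N\rightharpoonup r+\kappa &\quad\mbox{weakly* as measures on }[0,T]\times\T.
\end{align*}
Moreover, with $U=(u,e^{-r/2})$, the distribution $\pa_t\eta_z(U)+\pa_xq_z(U)$ is a measure on $(0,\infty)\times\T$ with total variation at most $C|\im z|^{-3}$, for every $z\in\C\setminus\R$.
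\end{theorem}

Although the friction may vanish even on the microscopic scale, the limit dissipates all the energy that the conservation laws permit. We set
$$
  r_*=\int_\T r^0dx, \quad u_*=\int_\T u^0dx, \quad e_*=\frac{u_*^2}{2}+p(r_*).
$$
By strict convexity, $\int_\T e^0dx>e_*$ unless the data are constant.

\begin{theorem}[Total dissipation]\label{thm.diss}
Every limit constructed in Theorem \ref{thm.lim} satisfies
$$
  m([0,\infty)\times\T)=\int_\T e^0dx-e_*.
$$
\end{theorem}

The same argument shows that the condition $N\gamma\to\infty$ cannot be weakened.

\begin{theorem}[Optimality]\label{thm.opt}
Let (A1) hold, let $(u^N,a^N)(0)$ be bounded in $L^\infty(\T)$, and let $(r^0,u^0)$ be nonconstant. If $N\gamma$ is bounded, then no subsequence of $(r^N,u^N)$ converges a.e.\ in $(0,\infty)\times\T$.
\end{theorem}

\begin{remark}[Scope]\rm
As usual for large data, the convergence is along subsequences, and we do not claim that entropy solutions are unique. The exponential force law is essential in Lemma \ref{lem.bal}. For nonintegrable springs, our method gives no information in the range $1/N\ll\gamma\ll1$.
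\qed\end{remark}

Section \ref{sec.lim} contains the proof of Theorem \ref{thm.lim}. Theorems \ref{thm.diss} and \ref{thm.opt} are derived in Sections \ref{sec.diss} and \ref{sec.opt} from a common decay lemma.

\section{Proof of Theorem \ref{thm.lim}: convergence to an entropy solution}\label{sec.lim}

We assume (A1)--(A2) and $N\ge5$. Constants $C$ do not depend on $N$, and test functions are real. The condition $N\gamma\to\infty$ is not used in Sections \ref{sec.est}--\ref{sec.comp}.

\subsection{Uniform estimates}\label{sec.est}

\begin{lemma}[Energy and gradient estimates]\label{lem.est}
The solution to \eqref{1.chain} is global and satisfies
$$
  \sup_{t\ge0}\av{u^2+a^2+|r|}+N\gamma\int_0^\infty\av{|\delta u|^2+|\delta a|^2}dt\le C.
$$
\end{lemma}

\begin{proof}
Let $p_j=p(r_j)=a_j^2$ and $w_j=u_j-\gamma\delta r_{j-1}$. Then $\dot w_j=N(p_{j-1}-p_j)$, and summation by parts gives
\begin{equation}\label{2.en}
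  \frac{d}{dt}\Big\langle\frac{u^2}{2}+p\Big\rangle=-N\gamma\av{|\delta u|^2}, \quad
  \frac{d}{dt}\Big\langle\frac{w^2}{2}+p\Big\rangle=N\gamma\av{\delta p\,\delta r}.
\end{equation}
The logarithmic mean is at most the arithmetic mean, so $-\delta p\,\delta r=2\delta(a^2)\delta(\log a)\ge4|\delta a|^2$. Both functionals are bounded at $t=0$ by (A1)--(A2). Since $\av{r}$ is conserved and $|r|\le r+2p(r)$, the estimate follows. For fixed $N$, it excludes blow-up.
\end{proof}

The next inequality will control the vacuum.

\begin{lemma}[Virial inequality]\label{lem.vir}
Suppose that $U^N\to U=(u,a)$ a.e.\ and in $L^2((0,T)\times\T)$ for all $T$. Then $r=-2\log a\in L^\infty(0,\infty;L^1(\T))$ and, up to a subsequence, $r^N\rightharpoonup r+\kappa$ with a bounded family $\kappa(t)\ge0$. For all $T>0$ and $0<\ell\le1/2$,
\begin{equation}\label{2.vir}
  \int_0^T\int_\T\big(u(u-u_\ell)+p(r)(r-r_\ell-\kappa_\ell)\big)dxdt\ge-C\sqrt\ell,
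\end{equation}
where $C$ is independent of $T$ and $\ell$. Furthermore, \eqref{1.vac} holds.
\end{lemma}

\begin{proof}
The first claims follow from Lemma \ref{lem.est} and Fatou's lemma, because $r^N\ge-p(r^N)$ and $p(r^N)$ converges in $L^1$.

For $\ell<1/2$, let $\mathcal A$ be the centered moving average over $2\lfloor\ell N\rfloor+1$ sites, and for $\ell=1/2$, let $\mathcal Af=\av{f}$. Define $Y$ by $N\delta Y=r^N-\mathcal Ar^N$ and $\av{Y}=0$. Then $\dot Y=u^N-\mathcal Au^N$ and $|Y_j|\le CN^{-1}\sum_{|i-j|\le\ell N}|r_i|$. Hence $\av{Y^2}\le C\ell$ for large $N$. Since $\mathcal A$ is symmetric and $\gamma\delta u=(\gamma/N)\dot r$, we have on the lattice
$$
  \frac{d}{dt}\Big(\av{uY}+\frac{\gamma}{2N}\av{r(r-\mathcal Ar)}\Big)
  =\av{u(u-\mathcal Au)+p(r)(r-\mathcal Ar)}.
$$
The term $\av{uY}$ is bounded by $C\sqrt\ell$. The second term under the derivative is nonnegative, and at $t=0$ it tends to zero by (A1)--(A2). We integrate over $(0,T)$ and let $N\to\infty$. The sequence $\mathcal Ar^N$ converges to $r_\ell+\kappa_\ell$ weakly* in $L^\infty$, and Fatou's lemma applies to $p(r^N)r^N\le1$. This proves \eqref{2.vir} and the integrability of $p(r)r$.

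By convexity and $p'=-p$, we have $p(r)(r-r_\ell)\le p(r_\ell)-p(r)$. The integral of the right-hand side over $\T$ is nonpositive by Jensen's inequality. Therefore,
$$
  0\le\int_0^T\int_\T p(r)\kappa_\ell\,dxdt\le\int_0^T\int_\T u(u-u_\ell)dxdt+C\sqrt\ell\to0
$$
as $\ell\to0$.
\end{proof}

\subsection{Entropy production}\label{sec.prod}

We define the symmetric matrix $L$ and the antisymmetric matrix $B$, with indices in $\Z/N\Z$, by
$$
  L_{jj}=u_j, \quad L_{j,j+1}=L_{j+1,j}=a_j, \quad B_{j+1,j}=-B_{j,j+1}=\frac{a_j}{2},
$$
all other entries being zero. Since $\dot a_j=-(N/2)a_j\delta u_j$, system \eqref{1.chain} is equivalent to
\begin{equation}\label{2.lax}
  \dot L=N[B,L]+N\gamma\diag(\delta u_j-\delta u_{j-1}).
\end{equation}
For a matrix $M$, we denote by $M^+_{jk}=M_{j+1,k+1}$ its translate, by $\|M\|$ its operator norm, and by $\|M\|_2^2=N^{-1}\sum_{j,k}|M_{jk}|^2$ the square of its normalized Hilbert--Schmidt norm. Then
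$$
  D:=L^+-L \quad\mbox{satisfies}\quad \|D\|_2^2=\av{|\delta u|^2+2|\delta a|^2}.
$$

Let $z\in\C\setminus\R$ and $G=(z-L)^{-1}$. This matrix equals its transpose, and $\|G\|\le|\im z|^{-1}$. Let $Q$ be the continuous, piecewise affine function with the values $a_jG_{j,j+1}$ at $x=(j+1)/N$. For a function $\phi$, we denote its cell averages by $\phi_j$ and set $\Phi=\diag(\phi_j)$ and
\begin{equation}\label{2.X}
  X^z_k[\phi]=(G^+\Phi G^+-G\Phi G)_{kk}=\big((G+G^+)\Phi GDG^+\big)_{kk}.
\end{equation}
The second expression follows from $G^+-G=G^+DG=GDG^+$, since transposition does not change diagonal entries.

\begin{lemma}[Balance law for the resolvent]\label{lem.bal}
For smooth $\phi(t,x)$,
$$
  \frac{d}{dt}\av{\phi_jG_{jj}}=\av{\dot\phi_jG_{jj}}+\int_\T Q\pa_x\phi\,dx
  -N\gamma\av{\delta u\,X^z[\phi]}-N\gamma\av{\delta u\,S},
$$
where
$$
  \av{|X^z[\phi]|^2}^{1/2}\le\frac{2\|\phi\|_{L^\infty}\|D\|_2}{|\im z|^3}, \quad
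  \av{|S|^2}^{1/2}\le\frac{\|\pa_x\phi\|_{L^2(\T)}}{N|\im z|^2}.
$$
\end{lemma}

\begin{proof}
By \eqref{2.lax}, $\dot G=N[B,G]+N\gamma G\diag(\delta u_k-\delta u_{k-1})G$. On the $j$th cell,
$$
  N[B,G]_{jj}=N(a_{j-1}G_{j-1,j}-a_jG_{j,j+1})=-\pa_xQ.
$$
By cyclicity of the trace and summation by parts, the friction contributes
$$
  N\gamma\av{(\delta u_k-\delta u_{k-1})(G\Phi G)_{kk}}
  =-N\gamma\av{\delta u_k(G^+\Phi^+G^+-G\Phi G)_{kk}}.
$$
This is the claimed identity with $S_k=(G^+(\Phi^+-\Phi)G^+)_{kk}$. The bounds follow from the inequality $\|M_1M_2M_3\|_2\le\|M_1\|\|M_2\|_2\|M_3\|$.
\end{proof}

It remains to express the resolvent through the local state.

\begin{lemma}[Local arcsine law]\label{lem.arc}
Consider a sequence of matrices of the form $L$, with sizes tending to infinity, and a sequence of sites $j$. Suppose that $U_{j+i}\to V\in\R\times[0,\infty)$ for every fixed $i\in\Z$. Then for every bounded continuous function $F$,
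$$
  F(L)_{jj}\to\eta_F(V), \quad a_jF(L)_{j,j+1}\to q_F(V).
$$
\end{lemma}

\begin{proof}
Let $(\mathbf e_k)$ be the standard basis. Each moment of the spectral measures of $L$ in the vectors $\mathbf e_j$ and $\mathbf e_j\pm\mathbf e_{j+1}$ involves finitely many entries near $j$. It therefore converges to the corresponding moment of the Jacobi operator on $\ell^2(\Z)$ with constant coefficients $V=(u,a)$. The spectral measures of this operator have compact support, so the convergence of the moments implies weak convergence. Its Fourier symbol is $u+2a\cos\theta$, and the result follows by polarization.
\end{proof}

\begin{corollary}[Entropy production]\label{cor.prod}
Suppose that $\delta U^N\to0$ in $L^2((0,T)\times\T)$. Then for $\phi\in C_0^\infty([0,T)\times\T)$,
\begin{equation}\label{2.prod}
\begin{aligned}
  \int_0^T\int_\T&\big(\eta_z(U^N)\pa_t\phi+q_z(U^N)\pa_x\phi\big)dxdt+\int_\T\eta_z(U^0)\phi(0)dx \\
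  &=N\gamma\int_0^T\av{\delta u\,X^z[\phi]}dt+o(1)\|\phi\|_{W^{1,3}((0,T)\times\T)},
\end{aligned}
\end{equation}
where $U^0=(u^0,a^0)$ and $o(1)\to0$ uniformly in $\phi$. The first term on the right-hand side is bounded by $C|\im z|^{-3}\|\phi\|_{L^\infty}$, with $C$ independent of $T$ and $z$.
\end{corollary}

\begin{proof}
By Lemma \ref{lem.arc} and a contradiction argument, for every $\eps>0$ there exists $n$ with the following property. If $N\ge n$, $|U_j|\le1/\eps$, and $|\delta U_i|\le1/n$ for $|i-j|\le n$, then
$$
  |G_{jj}-\eta_z(U_j)|+|Q-q_z(U_j)|\le\eps\quad\mbox{on the $j$th cell}.
$$
By Chebyshev's inequality, these conditions fail on a subset of $(0,T)\times\T$ of measure at most $CT\eps^2+o(1)$. Thus, both differences tend to zero in measure. They are bounded in $L^2$, because $|a_jG_{j,j+1}|$ and $|q_z(U_j)|$ are at most $a_j/|\im z|$. Hence, they tend to zero in $L^{3/2}$.

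At $t=0$, (A1) implies that $\delta U^N(0)\to0$ in $L^2(\T)$, and the same argument gives $G_{jj}(0)\to\eta_z(U^0)$ in $L^1(\T)$. We now integrate the identity of Lemma \ref{lem.bal} in time. By Lemma \ref{lem.est}, the term with $S$ is at most $C(z)(\gamma/N)^{1/2}\|\pa_x\phi\|_{L^2}$, and the term with $X^z$ has the stated bound.
\end{proof}

\subsection{Strong compactness}\label{sec.comp}

The Stieltjes transform of the arcsine law is explicit, and we have
\begin{equation}\label{2.expl}
  \eta_z^2=\frac{1}{(z-u-2a)(z-u+2a)}, \quad 2q_z=(z-u)\eta_z-1.
\end{equation}
The two factors in the denominator differ by $4a$, their mean is $z-u$, and their moduli are at least $|\im z|$. Consequently,
\begin{equation}\label{2.growth}
  |(z-u)\eta_z|\le\big(1+4a/|\im z|\big)^{1/2}.
\end{equation}

We use two classical facts on holomorphic functions in the upper half-plane with nonnegative imaginary part (Herglotz functions); see \cite{Don74}. Such a function $h$ has finite vertical limits at almost every real point. Furthermore, if $I$ is an open interval and $\im h(\cdot+\mathrm iy)\to0$ in $L^1_{\rm loc}(I)$ as $y\to0$, then $h$ extends holomorphically across $I$ and is real on $I$.

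\begin{lemma}[Compactness]\label{lem.comp}
Let $O\subset(0,\infty)\times\T$ be open and let $U^n:O\to\R\times(0,\infty)$ be such that $|U^n|^2+|\log a^n|$ is bounded in $L^1_{\rm loc}(O)$. Assume that $\pa_t\eta_z(U^n)+\pa_xq_z(U^n)$ is relatively compact in $W^{-1,3/2}_{\rm loc}(O)$ for every $z\in\C\setminus\R$. Then a subsequence of $(U^n)$ converges a.e.\ to a function with values in $\R\times(0,\infty)$.
\end{lemma}

\begin{proof}
{\em Step 1: Commutation relation.} A subsequence generates a Young measure. By the assumed bound, it consists of probability measures on $\R\times(0,\infty)$ with finite second moments. By \eqref{2.growth}, the pairs $(\eta_z,q_z)(U^n)$ are bounded in $L^4_{\rm loc}$. Their divergences are bounded in $W^{-1,4}_{\rm loc}$ and hence, by interpolation, relatively compact in $H^{-1}_{\rm loc}$. The div--curl lemma \cite{Mur78,Tar79} shows that at almost every point of $O$, the Young measure $\nu$, with expectation $\E$, satisfies
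$$
  \E[\eta_zq_\zeta-\eta_\zeta q_z]=\E[\eta_z]\E[q_\zeta]-\E[\eta_\zeta]\E[q_z].
$$
This holds first for $z,\zeta$ in a countable dense set and then, by continuity, for all $z,\zeta\in\C\setminus\R$. It suffices to show that such a measure $\nu$ is a Dirac mass.

The function $g(z)=\E[\eta_z]$ has nonzero imaginary part. We set
$$
  Z_z=\frac{\eta_z}{g(z)}, \quad h(z)=\E[(z-u)Z_z].
$$
Then $h$ is holomorphic in $\C\setminus\R$, and $h(\bar z)=\overline{h(z)}$. By \eqref{2.expl}, the commutation relation becomes
$$
  \E[Z_zZ_\zeta]=\frac{h(\zeta)-h(z)}{\zeta-z}.
$$
Let $z=\xi+\mathrm iy$ with $y>0$. The choice $\zeta=\bar z$ and the limit $\zeta\to z$ yield $\E[|Z_z|^2]=\im h(z)/y$ and $\E[Z_z^2]=h'(z)$. In particular, $h$ is a Herglotz function, and
\begin{equation}\label{2.imZ}
  2\E[(\im Z_z)^2]=\frac{\im h(z)}{y}-\re h'(z).
\end{equation}

{\em Step 2: Continuation of $h$.} Fix $(u_1,a_1)$ in the support of $\nu$ in $\R\times(0,\infty)$, set $I=(u_1-2a_1,u_1+2a_1)$, and let $J\subset I$ be compact. For $U$ close to $(u_1,a_1)$, the density of $\mu_U$ has a positive lower bound in a fixed neighborhood of $J$. Hence,
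\begin{equation}\label{2.glow}
  -\im g(\xi+\mathrm iy)\ge c>0\quad\mbox{for }\xi\in J,\ 0<y\le1.
\end{equation}
It follows that
$$
  \int_J\im h(\xi+\mathrm iy)d\xi\le c^{-2}\E\bigg[\int_Jy|\eta_{\xi+\mathrm iy}|^2d\xi\bigg].
$$
The inner integral is at most $\pi$ by Jensen's inequality. It tends to zero as $y\to0$ for every $a>0$, since \eqref{2.expl} gives
$$
  y|\eta_z|^2\le\frac{y}{2a}\bigg(\frac{1}{|z-u-2a|}+\frac{1}{|z-u+2a|}\bigg).
$$
By dominated convergence, $\im h(\cdot+\mathrm iy)\to0$ in $L^1_{\rm loc}(I)$. Thus, $h$ extends across $I$ with real values. The right-hand side of \eqref{2.imZ} therefore tends to zero as $y\to0$ for every $\xi\in I$.

{\em Step 3: Conclusion.} For a.e.\ $\xi\in I$, the limit $g(\xi+\mathrm i0)$ is finite, and it is not real by \eqref{2.glow}. On the open set $\{U:|\xi-u|>2a\}$, the limit of $\eta_z$ is real and nonzero, so $\im Z_z$ has a nonzero limit there. By Step 2 and Fatou's lemma, this set is $\nu$-negligible and hence disjoint from the support of $\nu$. We infer that
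$$
  [u_1-2a_1,u_1+2a_1]\subset[u_2-2a_2,u_2+2a_2]
$$
for every point $(u_2,a_2)$ of the support. Exchanging the two points shows that they coincide.
\end{proof}

\subsection{Truncated energy}\label{sec.trunc}

For $\Lambda>0$, we approximate $\lambda^2/2$ by
\begin{equation}\label{2.F}
  F_\Lambda(\lambda)=\frac{\Lambda^2\lambda^2}{2(\lambda^2+\Lambda^2)}
  =\frac{\Lambda^2}{2}+\frac{\Lambda^3}{2}\im\frac{1}{\mathrm i\Lambda-\lambda}.
\end{equation}
The corresponding friction term involves $W^\Lambda[\phi]=(\Lambda^3/2)\im X^{\mathrm i\Lambda}[\phi]$. We show that it has the sign of the energy dissipation, up to a small error, except at those sites where the local size $s_k=|L\mathbf e_k|+|L^+\mathbf e_k|$ is comparable to $\Lambda$.

\begin{lemma}[Dissipation of the truncated energy]\label{lem.trunc}
For every $0<\eps<1$, there exists a power of two $K$ such that for all $N\ge K$, $\Lambda>0$, and $|\phi|\le1$,
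$$
  \big|\av{\delta u\,W^\Lambda[\phi]}-\av{\phi|\delta u|^2\mathrm 1_{\{s\le\Lambda/K\}}}\big|
  \le C\eps\|D\|_2^2+C\|D\|_2\av{|\delta u|^2\mathrm 1_{\{\Lambda/K<s\le K\Lambda\}}}^{1/2},
$$
where $C$ is an absolute constant.
\end{lemma}

\begin{proof}
Let $R=(1+\mathrm iL/\Lambda)^{-1}=\mathrm i\Lambda(\mathrm i\Lambda-L)^{-1}$, so that $\|R\|\le1$. By \eqref{2.X},
$$
  W_k:=W^\Lambda_k[\phi]=\re(\beta_k^{\sf T}D\alpha_k), \quad
  \alpha_k=R^+\mathbf e_k, \quad \beta_k=\frac12R\Phi(R+R^+)\mathbf e_k.
$$
The vectors $\alpha_k$ and $\beta_k$ are the columns of two contractions. Therefore, the numbers $\omega_k=|D\alpha_k|+|D\beta_k|+|D\mathbf e_k|$ satisfy $\av{\omega^2}\le9\|D\|_2^2$. The two expressions in \eqref{2.X} give
\begin{equation}\label{2.W}
  |W_k|\le\Lambda, \quad |W_k|\le|\alpha_k|\omega_k\le\omega_k.
\end{equation}

{\em Step 1: Small entries.} It follows from $R-1=-\mathrm iRL/\Lambda$ that $|\alpha_k-\mathbf e_k|\le s_k/\Lambda$ and $|\beta_k-\phi_k\mathbf e_k|\le2s_k/\Lambda$. Since $D_{kk}=\delta u_k$,
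$$
  |W_k-\phi_k\delta u_k|\le\frac{2\omega_k}{K}\quad\mbox{if }s_k\le\Lambda/K.
$$

{\em Step 2: Large entries.} We claim that there exists $n=n(\eps)$ such that $|\alpha_k|\le\eps$ whenever
$$
  N\ge n, \quad s_k\ge n\Lambda, \quad d_k:=\max_{|i-k|\le n}|\delta U_i|\le s_k/n.
$$
Otherwise, there is a counterexample for every $n$. Along a subsequence, the matrices $L^+/s_k$ satisfy the hypothesis of Lemma \ref{lem.arc} at the site $k$, with a limit $V=(u,a)$ such that $2(u^2+2a^2)^{1/2}=1$. We have $|\alpha_k|^2=(\Lambda^2(\Lambda^2+(L^+)^2)^{-1})_{kk}$ and $\Lambda/s_k\to0$. Hence, for every $\tau>0$,
$$
  \eps^2\le\limsup_{n\to\infty}|\alpha_k|^2\le\int\frac{\tau^2}{\tau^2+\lambda^2}d\mu_V(\lambda).
$$
As $\tau\to0$, the right-hand side tends to $\mu_V(\{0\})$, which vanishes because $V\ne0$. This contradiction proves the claim.

Now let $K\ge n$ and $s_k>K\Lambda$. Then either $|\alpha_k|\le\eps$ or $\Lambda<s_k/K<nd_k/K$. In both cases, \eqref{2.W} yields
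$$
  |W_k|\le\eps\omega_k+\frac{nd_k}{K}.
$$

{\em Step 3: Summation.} We have $\av{d^2}\le(2n+1)\|D\|_2^2$, and we choose $K\ge n(2n+1)^{1/2}/\eps$. On the remaining sites, we use $|W_k|\le\omega_k$. The lemma follows from the Cauchy--Schwarz inequality.
\end{proof}

For the rest of this section, let $N\gamma\to\infty$. Then $\delta U^N\to0$ in $L^2((0,\infty)\times\T)$ by Lemma \ref{lem.est}. We pass to a subsequence such that, for every $\rho\in2^\Z$, the measures
$$
  N\gamma|\delta u^N|^2\mathrm 1_{\{s\le\rho\}}dxdt
$$
converge vaguely on $[0,\infty)\times\T$ to some $m_\rho$, and their total masses converge to some $M_\rho$. Both are nondecreasing in $\rho$ and bounded. As $\rho\to\infty$, the measures $m_\rho$ converge in total variation to a finite measure $m\ge0$. From now on, $\Lambda$ is a power of two. For fixed $K$,
\begin{equation}\label{2.M}
  M_{K\Lambda}-M_{\Lambda/K}\to0\quad\mbox{as }\Lambda\to\infty.
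\end{equation}

\begin{corollary}[No concentration of energy]\label{cor.conc}
Along this subsequence,
$$
  \lim_{\Lambda\to\infty}\limsup_{N\to\infty}\,\sup_{t\ge0}\av{|U^N|^2\mathrm 1_{\{|U^N|>\Lambda\}}}=0.
$$
\end{corollary}

\begin{proof}
Let $\Theta(t)=\av{(L^2/2-F_\Lambda(L))_{jj}}$. The function $\lambda^2/2-F_\Lambda(\lambda)=\lambda^4/(2(\lambda^2+\Lambda^2))$ is convex and increasing in $\lambda^2$, and $(L^2)_{jj}\ge|U_j|^2$. Jensen's inequality for the spectral measures gives
$$
  \Theta\ge\frac14\av{|U|^2\mathrm 1_{\{|U|>\Lambda\}}}.
$$
Since $\av{(L^2/2)_{jj}}$ is the energy, \eqref{2.en} and Lemma \ref{lem.bal} with $\phi=1$ show that
$$
  \dot\Theta=-N\gamma\av{|\delta u|^2}+N\gamma\av{\delta u\,W^\Lambda[1]}.
$$
We apply Lemmas \ref{lem.trunc} and \ref{lem.est}, as well as the convergence of $G_{jj}(0)$ from the proof of Corollary \ref{cor.prod}:
$$
  \limsup_{N\to\infty}\,\sup_{t\ge0}\Theta(t)\le\int_\T\big(e^0-\eta_{F_\Lambda}(U^0)\big)dx
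  +C\eps+C(M_{K\Lambda}-M_{\Lambda/K})^{1/2}.
$$
The integral tends to zero as $\Lambda\to\infty$ by monotone convergence. We conclude by using \eqref{2.M} and then letting $\eps\to0$.
\end{proof}

\subsection{Limit $N\to\infty$}

In two variables, bounded sets of measures are relatively compact in $W^{-1,3/2}_{\rm loc}$. By Corollary \ref{cor.prod} and Lemma \ref{lem.comp}, a further subsequence of $(U^N)$ converges a.e.\ to some $U=(u,a)$ with $a>0$. By Corollary \ref{cor.conc}, it converges in $L^2((0,T)\times\T)$ for all $T$. Lemma \ref{lem.vir} provides $r$ and $\kappa$ and shows \eqref{1.vac}.

The viscous stress $\gamma\delta u^N$ has $L^2$ norm at most $C(\gamma/N)^{1/2}$. We can thus pass to the limit in the weak form of \eqref{1.chain} and obtain \eqref{1.w1}--\eqref{1.w2}. The limit in \eqref{2.prod} gives the bound on $\pa_t\eta_z(U)+\pa_xq_z(U)$ stated in Theorem \ref{thm.lim}.

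The energy flux is not controlled by Lemma \ref{lem.est}. We estimate it for the limit solution by an interaction identity, a device used for instance in \cite{GoPe13}.

\begin{lemma}[Integrability of the energy flux]\label{lem.flux}
Let $\sigma=|u|+2a$. Then $a^2\sigma\in L^1((0,T)\times\T)$ for all $T>0$.
\end{lemma}

\begin{proof}
Let $\Lambda\ge1$ and
$$
  H(\lambda)=\frac{\Lambda^3\lambda^2}{(\lambda^2+4\Lambda^2)(\lambda-\mathrm i\Lambda)}
  =(\lambda+\mathrm i\Lambda)b(\lambda), \quad
  b(\lambda)=\frac{\Lambda^3\lambda^2}{(\lambda^2+4\Lambda^2)(\lambda^2+\Lambda^2)}.
$$
We abbreviate $\eta=\eta_H(U)$ and $q=q_H(U)$. The function $\Lambda^{-3}H$ is a linear combination of $(z-\lambda)^{-1}$, $z\in\{\mathrm i\Lambda,\pm2\mathrm i\Lambda\}$, with coefficients independent of $\Lambda$. Thus, $\eta$ is a bounded function, and $f=\pa_t\eta+\pa_xq$ is a measure whose total variation is bounded uniformly in $\Lambda$. Moreover, $|H|\le\lambda^2$ and $|H'|\le C\Lambda$, so \eqref{1.eta} gives
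$$
  \|\eta\|_{L^\infty(0,\infty;L^1(\T))}\le C, \quad \|q\|_{L^\infty(0,\infty;L^1(\T))}\le C\Lambda.
$$

We mollify $\eta$, $q$, and $f$ in $(t,x)$, which preserves these bounds. Let $\psi$ be the primitive with mean zero of $\bar\eta-\int_\T\bar\eta\,dx$. Then $|\psi|\le C$, and integration by parts shows that
$$
  \bigg|\frac{d}{dt}\int_\T\psi\eta\,dx-\int_\T(\bar\eta q-\bar q\eta)dx\bigg|
  \le C\|\eta\|_{L^1(\T)}\big(\|q\|_{L^1(\T)}+\|f\|_{L^1(\T)}\big).
$$
We integrate in time and remove the mollification, which is possible since $\eta\in L^\infty$ and $q\in L^1$:
$$
  \bigg|\int_0^T\int_\T\im(\bar\eta q)dxdt\bigg|\le C(T)\Lambda.
$$
On the other hand, \eqref{1.eta} and symmetrization yield
$$
  -\im(\bar\eta q)=\frac\Lambda4\iint b(\lambda)b(\lambda')(\lambda-\lambda')^2d\mu_U(\lambda)d\mu_U(\lambda')\ge0.
$$
If $\sigma\le\Lambda$, then $b(\lambda)\ge\lambda^2/(10\Lambda)$ on the support of $\mu_U$. Furthermore,
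$$
  \iint\lambda^2\lambda'^2(\lambda-\lambda')^2d\mu_Ud\mu_U\ge ca^2\sigma^4.
$$
Indeed, after the substitution $\lambda=u+2a\cos\theta$, the left-hand side is $a^2$ times a homogeneous quartic polynomial in $(u,a)$ that is positive away from the origin. We infer that the integral of $a^2\sigma^4$ over $\{\sigma\le\Lambda,\ t<T\}$ is at most $C(T)\Lambda^2$. Hence,
$$
  \int_0^T\int_\T a^2\sigma\mathrm 1_{\{\Lambda/2<\sigma\le\Lambda\}}dxdt\le\frac{C(T)}{\Lambda},
$$
and summation over $\Lambda=1,2,4,\ldots$ proves the lemma.
\end{proof}

It remains to show \eqref{1.w3}. Let $|\phi|\le1$. We take $z=\mathrm i\Lambda$ in \eqref{2.prod} and multiply the imaginary part by $\Lambda^3/2$. The constant in \eqref{2.F} does not contribute to the weak formulation. By Lemma \ref{lem.trunc}, the limit $N\to\infty$ gives
\begin{align*}
  \bigg|\int_0^\infty\int_\T&\big(\eta_{F_\Lambda}(U)\pa_t\phi+q_{F_\Lambda}(U)\pa_x\phi\big)dxdt
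  +\int_\T\eta_{F_\Lambda}(U^0)\phi(0)dx-\int\phi\,dm_{\Lambda/K}\bigg| \\
  &\le C\eps+C(M_{K\Lambda}-M_{\Lambda/K})^{1/2}.
\end{align*}
As $\Lambda\to\infty$, we have $\eta_{F_\Lambda}\to e$ and $q_{F_\Lambda}\to up(r)$ pointwise. Moreover, $0\le\eta_{F_\Lambda}\le e$ and $|q_{F_\Lambda}|\le a^2\sigma$, since $|F_\Lambda'(\lambda)|\le|\lambda|$. By Lemma \ref{lem.flux}, dominated convergence, and \eqref{2.M}, identity \eqref{1.w3} holds up to an error $C\eps$. As $\eps$ is arbitrary, Theorem \ref{thm.lim} is proved.

\section{Proof of Theorem \ref{thm.diss}: total dissipation}\label{sec.diss}

We derive decay from compactness by the rescaling argument of Chen and Frid \cite{ChFr99}. The virial inequality ensures that no vacuum remains in the final state. Indeed, the total mass of $r+\kappa$ is $r_*$ and the mean of $u$ is $u_*$, so \eqref{2.vir} with $\ell=1/2$ becomes
\begin{equation}\label{3.vir}
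  \int_0^T\int_\T\big((u-u_*)^2+p(r)(r-r_*)\big)dxdt\ge-C\quad\mbox{for all }T>0.
\end{equation}

\begin{lemma}[Decay]\label{lem.decay}
Let $U=(u,e^{-r/2})$ satisfy \eqref{3.vir}, $r\in L^\infty(0,\infty;L^1(\T))$, and $\int_\T u\,dx=u_*$ for a.e.\ $t$. Assume that the functions $|U(t)|^2$, for $t$ outside a null set, are uniformly integrable on $\T$. Assume also that $\pa_t\eta_z(U)+\pa_xq_z(U)$ is a finite measure on $(0,\infty)\times\T$ for all $z\in\C\setminus\R$. Then
$$
  \liminf_{T\to\infty}\frac1T\int_0^T\int_\T e\,dxdt\le e_*.
$$
\end{lemma}

\begin{proof}
For $n\in\N$, let $V^n(t,x)=U(nt,nx)$ on $(0,1)\times\T$. The total variation of the measure $\pa_t\eta_z(V^n)+\pa_xq_z(V^n)$ is bounded by that of $\pa_t\eta_z(U)+\pa_xq_z(U)$. By Lemma \ref{lem.comp} and uniform integrability, a subsequence of $(V^n)$ converges a.e.\ and in $L^2$ to some $V=(\hat u,e^{-\hat r/2})$ with $\hat r$ finite a.e.

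The function $t\mapsto\int_\T\eta_z(U(t))dx$ has bounded variation and hence a limit as $t\to\infty$. Since $V^n$ has period $1/n$ in $x$, the functions $\eta_z(V^n)$ converge weakly to this constant. Countably many of the values $\eta_z(V)$ determine $V$, so $V$ is constant. In particular, $\hat u=u_*$.

We divide \eqref{3.vir} with $T=n$ by $n$. Since $p(r)(r-r_*)$ is bounded from above, Fatou's lemma gives $p(\hat r)(\hat r-r_*)\ge0$, that is, $\hat r\ge r_*$. Along the subsequence, the time averages of the energy converge to $u_*^2/2+p(\hat r)\le e_*$.
\end{proof}

The limit constructed in Section \ref{sec.lim} satisfies the hypotheses of Lemma \ref{lem.decay}; the uniform integrability follows from Corollary \ref{cor.conc} and Fatou's lemma. By \eqref{1.w3}, for a.e.\ $t>0$,
$$
  \int_\T e(t)dx=\int_\T e^0dx-m([0,t]\times\T).
$$
The right-hand side is nonincreasing, and its limit is at most $e_*$ by Lemma \ref{lem.decay}. The left-hand side is at least $e_*$ by Jensen's inequality, because $\int_\T r\,dx\le r_*$. This proves Theorem \ref{thm.diss}.

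\section{Proof of Theorem \ref{thm.opt}: optimality of the threshold}\label{sec.opt}

Let $N\gamma\le C$. Then (A2) holds. Suppose that a subsequence of $(r^N,u^N)$, and hence of $(U^N)$, converges a.e.

Since $B$ is antisymmetric, the commutator in \eqref{2.lax} can be removed by a time-dependent orthogonal conjugation. Together with $|u_j|\le\|L\|$, this gives
$$
  \|L(t)\|\le\|L(0)\|+4N\gamma\int_0^t\|L(\tau)\|d\tau.
$$
By Gronwall's lemma, $(U^N)$ is bounded in $L^\infty((0,T)\times\T)$ for every $T$. It therefore converges in $L^2((0,T)\times\T)$ to some $U$. Lemma \ref{lem.vir} shows that $U=(u,e^{-r/2})$ with $r\in L^\infty(0,\infty;L^1(\T))$ and that \eqref{3.vir} holds.

Strong convergence implies that $\delta U^N\to0$ in $L^2((0,T)\times\T)$. Since $N\gamma$ is bounded,
$$
  N\gamma\int_0^T\|D\|_2^2dt\to0.
$$
Hence, by \eqref{2.en}, the limit conserves the energy:
\begin{equation}\label{4.cons}
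  \int_\T e(t)dx=\int_\T e^0dx\quad\mbox{for a.e. }t>0.
\end{equation}
By Lemma \ref{lem.bal}, the right-hand side of \eqref{2.prod} also tends to zero. Thus, $\pa_t\eta_z(U)+\pa_xq_z(U)=0$, and $\int_\T\eta_z(U(t))dx=\int_\T\eta_z(U^0)dx$ for a.e.\ $t$ and all $z\in\C\setminus\R$.

A measure is determined by its Stieltjes transform, so $\int_\T\mu_{U(t,x)}dx=\int_\T\mu_{U^0(x)}dx$. The measure on the right has compact support. Consequently, $U\in L^\infty((0,\infty)\times\T)$, and all hypotheses of Lemma \ref{lem.decay} are satisfied. Together with \eqref{4.cons}, that lemma gives $\int_\T e^0dx\le e_*$. This is impossible for nonconstant data, and Theorem \ref{thm.opt} follows.

\begin{thebibliography}{99}

\bibitem{BrDe03} D.~Bresch and B.~Desjardins. Existence of global weak solutions for a 2D viscous shallow water equations and convergence to the quasi-geostrophic model. {\em Commun. Math. Phys.} 238 (2003), 211--223.

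\bibitem{ChFr99} G.-Q.~Chen and H.~Frid. Decay of entropy solutions of nonlinear conservation laws. {\em Arch. Ration. Mech. Anal.} 146 (1999), 95--127.

\bibitem{ChPe10} G.-Q.~Chen and M.~Perepelitsa. Vanishing viscosity limit of the Navier--Stokes equations to the Euler equations for compressible fluid flow. {\em Commun. Pure Appl. Math.} 63 (2010), 1469--1504.

\bibitem{DeMc98} P.~Deift and K.~T-R McLaughlin. A continuum limit of the Toda lattice. {\em Mem. Amer. Math. Soc.} 131 (1998), no.~624.

\bibitem{DiP83} R.~DiPerna. Convergence of approximate solutions to conservation laws. {\em Arch. Ration. Mech. Anal.} 82 (1983), 27--70.

\bibitem{Don74} W.~Donoghue. {\em Monotone Matrix Functions and Analytic Continuation}. Springer, New York, 1974.

\bibitem{Fla74} H.~Flaschka. The Toda lattice. II. Existence of integrals. {\em Phys. Rev. B} 9 (1974), 1924--1925.

\bibitem{Fri11} J.~Fritz. Microscopic theory of isothermal elastodynamics. {\em Arch. Ration. Mech. Anal.} 201 (2011), 209--249.

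\bibitem{GeLe16} P.~Germain and P.~LeFloch. Finite energy method for compressible fluids: the Navier--Stokes--Korteweg model. {\em Commun. Pure Appl. Math.} 69 (2016), 3--61.

\bibitem{GoPe13} F.~Golse and B.~Perthame. Optimal regularizing effect for scalar conservation laws. {\em Rev. Mat. Iberoam.} 29 (2013), 1477--1504.

\bibitem{HoLa91} T.~Hou and P.~Lax. Dispersive approximations in fluid dynamics. {\em Commun. Pure Appl. Math.} 44 (1991), 1--40.

\bibitem{Kan68} Ya.~Kanel'. On a model system of equations of one-dimensional gas motion. {\em Differ. Uravn.} 4 (1968), 721--734.

\bibitem{KiVi19} R.~Killip and M.~Vi\c{s}an. KdV is well-posed in $H^{-1}$. {\em Ann. Math.} 190 (2019), 249--305.

\bibitem{KuVa99} A.~Kuijlaars and W.~Van Assche. The asymptotic zero distribution of orthogonal polynomials with varying recurrence coefficients. {\em J. Approx. Theory} 99 (1999), 167--197.

\bibitem{Lax86} P.~Lax. On dispersive difference schemes. {\em Physica D} 18 (1986), 250--254.

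\bibitem{LPT94} P.-L.~Lions, B.~Perthame, and E.~Tadmor. Kinetic formulation of the isentropic gas dynamics and $p$-systems. {\em Commun. Math. Phys.} 163 (1994), 415--431.

\bibitem{MaOl18} S.~Marchesani and S.~Olla. Hydrodynamic limit for an anharmonic chain under boundary tension. {\em Nonlinearity} 31 (2018), 4979--5035.

\bibitem{Mur78} F.~Murat. Compacit\'e par compensation. {\em Ann. Scuola Norm. Sup. Pisa Cl. Sci.} 5 (1978), 489--507.

\bibitem{Neu44} J.~von Neumann. Proposal and analysis of a new numerical method for the treatment of hydrodynamical shock problems (1944). In: {\em Collected Works}, Vol.~VI. Pergamon, Oxford, 1963.

\bibitem{NeRi50} J.~von Neumann and R.~Richtmyer. A method for the numerical calculation of hydrodynamic shocks. {\em J. Appl. Phys.} 21 (1950), 232--237.

\bibitem{PeRy07} B.~Perthame and L.~Ryzhik. Moderate dispersion in conservation laws with convex fluxes. {\em Commun. Math. Sci.} 5 (2007), 473--484.

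\bibitem{Sch82} M.~Schonbek. Convergence of solutions to nonlinear dispersive equations. {\em Commun. Partial Differ. Eqs.} 7 (1982), 959--1000.

\bibitem{She94} J.~Shearer. Global existence and compactness in $L^p$ for the quasi-linear wave equation. {\em Commun. Partial Differ. Eqs.} 19 (1994), 1829--1877.

\bibitem{Tar79} L.~Tartar. Compensated compactness and applications to partial differential equations. In: {\em Nonlinear Analysis and Mechanics: Heriot--Watt Symposium}, Vol.~IV, pp.~136--212. Pitman, Boston, 1979.

\bibitem{VDO91} S.~Venakides, P.~Deift, and R.~Oba. The Toda shock problem. {\em Commun. Pure Appl. Math.} 44 (1991), 1171--1242.

\bibitem{Wag87} D.~Wagner. Equivalence of the Euler and Lagrangian equations of gas dynamics for weak solutions. {\em J. Differ. Eqs.} 68 (1987), 118--136.

\end{thebibliography}

\end{document}
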